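\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ts}{\tau^{\mathrm{s}}}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\err}{\mathrm{err}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}

\title{\bf Simplicial triangulations up to the Heawood bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count, up to subexponential factors, the simplicial triangulations with $2n$ faces and genus $g$ when $g/n\to 1/2$, for all values of $g$ up to the bound given by the Euler formula. In particular, when $v\equiv 0,3,4,7 \pmod{12}$, the complete graph $K_v$ triangulates an orientable surface in $\big((1+o(1))v/\ee^2\big)^{v(v-1)/3}$ ways. The right power of $v$ was not previously known.

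The construction applies to other dense graphs. We show that every large graph with $v$ vertices, $m$ edges and minimum degree at least $0.83v$ has genus exactly $\lceil (m-3v+6)/6\rceil$, and we identify the best constant in place of $0.83$ as the threshold for fractional triangle decompositions. This answers a question of Mohar and Thomassen, and gives a new proof of the Ringel--Youngs theorem for large $v$. The main tool is an absorber made of edge flips.
\end{abstract}

\section*{Introduction}

\paragraph{Counting triangulations in high genus.}
Let $\tau(n,g)$ be the number of rooted triangulations with $2n$ faces of the orientable surface of genus $g$, where loops and multiple edges are allowed. Such a triangulation has $3n$ edges and
\[ v=n+2-2g \]
vertices. Budzinski and Louf \cite{BL} found the local limit of a uniform triangulation $T_{n,g}$ when $g/n\to\theta<1/2$. They also estimated $\tau(n,g)$ up to a factor $\ee^{o(n)}$ on the whole range $\theta\in[0,1/2]$. At the endpoint, their result \cite[Theorem 3]{BL} reads
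\begin{equation}\label{eq_BL}
\tau(n,g)=n^{2g}\exp\Big(n\log\frac6\ee+o(n)\Big)\qquad\text{if } \frac gn\to\frac12 .
\end{equation}
Much has since been learnt about $T_{n,g}$ for $\theta<1/2$, including isoperimetric inequalities \cite{BCL}, typical distances \cite{Lions} and the existence of large expander subgraphs \cite{LiLo}. These works all allow loops and multiple edges. The case of \emph{simplicial} (or type-III) triangulations, where both are forbidden, is raised as a question in \cite{BL}.

\paragraph{The Heawood bound.}
For simplicial triangulations, the endpoint $\theta=1/2$ contains the oldest problem of the subject. The edges are distinct pairs of vertices, so the \emph{density}
\[ \rho=\rho(n,g)=3n\Big/\binom v2 \]
is at most $1$. Equality means that the complete graph $K_v$ triangulates the surface, which requires $v\equiv0,3,4,7\pmod{12}$. The existence of such a triangulation, and more generally the value of the genus of $K_v$, is the content of Heawood's map colour conjecture of 1890. It was proved by Ringel and Youngs \cite{RY,Ringel} with explicit algebraic constructions, organized according to the residue of $v$ modulo $12$. Jungerman and Ringel \cite{JR} then showed that the condition $\rho\le1$ is sufficient for existence, with one exception in genus $2$.

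Much less is known about the number of these triangulations. For $K_v$, there is an easy upper bound $v^{v^2/3}$. The known lower bounds come from varying the explicit constructions. They are of the form $2^{cv}$ \cite{KV}, of the form $2^{cv^2}$ for some residue classes \cite{BGGS}, and of the form $v^{cv^2}$, with a small constant $c$, for special values of $v$ \cite{GK}.

\paragraph{Asymptotics in the full range of densities.}
Let $\ts(n,g)$ be the number of rooted simplicial triangulations of genus $g$ with $2n$ faces. We set
\[ \varphi(\rho)=1+\frac{1-\rho}{\rho}\log(1-\rho), \]
which extends continuously to $[0,1]$ with $\varphi(0)=0$ and $\varphi(1)=1$. Here is the simplicial counterpart of \eqref{eq_BL}.

\begin{thm}\label{thm_count}
Let $n\to+\infty$ and $g/n\to1/2$, with $\rho=\rho(n,g)\le1$. Then
\[ \ts(n,g)=n^{2g}\exp\Big(n\log\frac6\ee-3n\varphi(\rho)+o(n)\Big). \]
\end{thm}

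By \eqref{eq_BL}, this can be rewritten as
\[ \P\big(T_{n,g}\text{ is simplicial}\big)=\ee^{o(n)}\prod_{i=0}^{3n-1}\Big(1-i\Big/\binom v2\Big). \]
In other words, at the exponential scale, the edges of $T_{n,g}$ avoid each other exactly as often as $3n$ independent uniform pairs of vertices. This remains true when every pair has to be used.

\begin{thm}\label{thm_complete}
As $v\to+\infty$ with $v\equiv0,3,4,7\pmod{12}$, the number of triangular embeddings of $K_v$ in an orientable surface is
\[ \Big((1+o(1))\frac{v}{\ee^2}\Big)^{v(v-1)/3}. \]
\end{thm}

The formula is the same whether or not we identify isomorphic embeddings, since $v!=\ee^{o(v^2)}$.

\paragraph{The genus of dense graphs.}
Our construction uses no symmetry of the graph. Mohar and Thomassen \cite[Section 4.4]{MT} asked whether there is a constant $d<1$ such that every graph with $v$ vertices and minimum degree at least $dv$ triangulates a surface, as soon as its number of edges is compatible with the Euler formula. We answer this for large $v$.

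A \emph{fractional triangle decomposition} of a graph is a family of nonnegative weights on its triangles, such that the total weight on each edge is $1$. Let $d_*$ be the infimum of the numbers $d$ such that all large graphs of minimum degree at least $dv$ have one. It is known that $3/4\le d_*<0.83$ (see \cite{DP}), and the value $3/4$ is the one predicted by Nash-Williams.

\begin{thm}\label{thm_genus}
Let $d>d_*$. If $v$ is large enough, every graph with $v$ vertices, $m$ edges and minimum degree at least $dv$ has orientable genus and non-orientable genus equal to
\[ \Big\lceil\frac{m-3v+6}{6}\Big\rceil\qquad\text{and}\qquad\Big\lceil\frac{m-3v+6}{3}\Big\rceil \]
respectively. If $m\equiv3v\pmod 6$, it has $v^{(2/3+o(1))m}$ orientable triangular embeddings. For every $d<d_*$, both formulas for the genus fail for arbitrarily large graphs. Finally, for fixed $p\in(0,1]$, both hold with probability $1-o(1)$ for the random graph $G(v,p)$.
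\end{thm}

For $K_v$, the first formula is $\lceil(v-3)(v-4)/12\rceil$. We thus recover the Ringel--Youngs theorem for large $v$, with no case distinction. For random graphs \cite{AG,RT} and for general dense graphs \cite{JM}, the genus was known up to a factor $1+o(1)$.

\paragraph{Typical triangulations.}
Theorem~\ref{thm_count} and its proof also describe a uniform simplicial triangulation.

\begin{thm}\label{thm_typical}
Under the assumptions of Theorem~\ref{thm_count}, the dual of a uniform rooted simplicial triangulation converges locally to the $3$-regular tree. If moreover $\rho$ is bounded away from $0$, then its graph is quasirandom: with probability $1-o(1)$, for all sets of vertices $A$ and $B$, the number of oriented edges from $A$ to $B$ is $\rho|A||B|+o(v^2)$.
\end{thm}

\paragraph{Strategy of the proof.}
A triangular embedding is a partition of the oriented edges into directed triangles, such that the triangles around each vertex form a single cycle. Without the last condition, this is a problem of design theory. We follow the general plan used by Keevash \cite{Keevash} to count designs: a random greedy packing provides most of the triangles and the lower bound, and the entropy method of Linial and Luria \cite{LiLu} provides the upper bound. The idea of turning an almost complete packing into an almost triangular embedding goes back to \cite{AG,RT}.

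The difficulty is to finish exactly. The condition at each vertex is global, and the existence theorems for designs do not control it. Our approach is to use only operations that are performed inside a surface, so that this condition is never lost. We first embed the graph minus a small set of reserved edges, with almost all faces triangular. We close the long faces by adding handles, which consumes an unpredictable part of the reserved edges. The remaining ones are then drawn as diagonals of quadrilateral and pentagonal faces that were planted at the beginning.

This last step is an instance of the absorbing method \cite{RRS}, and its design is the main new idea. A quadrilateral can absorb either of its two diagonals, by a flip. Quadrilaterals alone are too rigid, but a pentagon and a few chains of quadrilaterals can absorb any one of three given edges. Copies of this gadget, arranged along a robust bipartite graph of Montgomery \cite{Mont}, absorb any set of reserved edges of the right size. Since flips change the degrees, no divisibility condition appears at the vertices. The only constraint left is one congruence, which is the Euler formula.

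\paragraph{What is not covered.}
All our results are asymptotic, and we have not tried to make the lower bound on $v$ explicit. We do not treat simplicial triangulations with $\theta<1/2$, and we count only orientable embeddings. It would be interesting to know how small $p$ can be in Theorem~\ref{thm_genus}.

\paragraph{Structure of the paper.}
Section~\ref{sec_prelim} fixes the notation and states the tools that we borrow. In Section~\ref{sec_packing}, we analyse the greedy packing and state the general embedding result, Proposition~\ref{prop_main}. The absorber is built in Section~\ref{sec_absorber}. Section~\ref{sec_closing} contains the proofs of Proposition~\ref{prop_main} and Theorem~\ref{thm_genus}. The upper bound and Theorems~\ref{thm_count}, \ref{thm_complete} and~\ref{thm_typical} are proved in Section~\ref{sec_asympt}.

\tableofcontents

\section{Preliminaries}\label{sec_prelim}

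\subsection{Definitions}

Graphs are simple. Each edge gives two \emph{arcs}, one in each direction. Directed cycles have length at least $3$ and distinct vertices, and are considered up to rotation. Note that two distinct directed triangles share at most one arc.

An \emph{embedding} of a connected graph $G$ is the choice, for each vertex $y$, of a cyclic permutation $\sigma_y$ of its neighbours. Its \emph{faces} are the closed walks in which the arc $(x,y)$ is followed by the arc $(y,\sigma_y(x))$. Each arc belongs to exactly one face. A \emph{corner} is a passage of a face through a vertex. Gluing a disc to each face gives an oriented surface. If $G$ has $v$ vertices and $m$ edges, the genus $g$ of this surface satisfies
\begin{equation}\label{eq_euler}
6g=m-3v+6+\sum_{F\text{ face}}\big(|F|-3\big).
\end{equation}
This formula also holds in the presence of multiple edges. The embedding is \emph{triangular} if all faces have length $3$.

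Given two corners, we can \emph{insert} a new edge between them, and the result is again an embedding. If the two corners belong to the same face, this face is split in two. Otherwise, their two faces are merged.

Let $\F$ be a family of arc-disjoint directed cycles of $G$. The \emph{link} of a vertex $y$ is the directed graph on the neighbours of $y$ which has an arrow from $x$ to $z$ whenever a cycle of $\F$ visits $x,y,z$ consecutively. It is a disjoint union of directed paths (possibly reduced to a point) and cycles (possibly of length $2$). We say that $\F$ is \emph{open} if no link contains a cycle. For example, a family of edge-disjoint directed cycles is open.

\begin{lem}\label{lem_open}
If $\F$ is open, then $G$ has an embedding in which all the cycles of $\F$ are faces.
\end{lem}

\begin{proof}
To define $\sigma_y$, concatenate the paths of the link of $y$ in any cyclic order.
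\end{proof}

Let $L(n,g)$ be the number of pairs formed by a connected graph on $\{1,\dots,v\}$ with $3n$ edges and a triangular embedding of this graph, where $v=n+2-2g$. Rooted maps have no nontrivial automorphism, so
\begin{equation}\label{eq_labels}
v!\,\ts(n,g)=6n\,L(n,g).
\end{equation}

\subsection{Tools}

We will use the following result of Montgomery.

\begin{lem}\cite[Lemma 10.7]{Mont}\label{lem_template}
For every large enough $h$, there is a bipartite graph of maximum degree at most $100$, with classes $\mathcal X$ and $\mathcal Y\sqcup\mathcal Z$ of sizes $|\mathcal X|=3h$ and $|\mathcal Y|=|\mathcal Z|=2h$, with the following property. For every $\mathcal Z'\subset\mathcal Z$ of size $h$, there is a perfect matching between $\mathcal X$ and $\mathcal Y\cup\mathcal Z'$.
\end{lem}

We also use the Chernoff bounds, the bounded differences inequality, and Freedman's inequality \cite{Freedman}. The latter states that if a martingale has increments bounded by $K$ and conditional variances summing to at most $V$, then the probability that it ever moves by $t$ from its initial value is at most $2\exp(-t^2/(2V+2Kt))$.

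In Sections~\ref{sec_packing} to~\ref{sec_closing}, a number $\eps>0$ is fixed and $v\to+\infty$. The constants $c,C>0$ and those implicit in $O(\cdot)$ may depend on $\eps$ and change from line to line, unless they are said to be absolute. We write $x=y\pm z$ for $|x-y|\le z$.

\section{Covering almost all the arcs}\label{sec_packing}

\subsection{The greedy packing}

The next lemma is a weighted version of the usual analysis of the random greedy matching (see e.g. \cite{BB}). We give the proof, because we also need to keep track of the links.

\begin{lem}\label{lem_greedy}
There is an absolute constant $b\in(0,1/100]$ with the following property. Let $\A$ be a set of $N\ge\eps v^2$ arcs of a graph with $v$ vertices, and let $\F_0$ be an open family that uses no arc of $\A$. Let $w$ be a function from the directed triangles of $\A$ to $[0,v^{-1/2}]$, such that the total weight on each arc of $\A$ is $1\pm1/v$. Set $I=\lceil(1-v^{-b})N/3\rceil$.

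Call a family $\D$ of $I$ arc-disjoint directed triangles of $\A$ \emph{successful} if it has a subfamily $\D'$ such that $\F_0\cup\D'$ is open and, for each vertex $x$, at most $3v^{1-b}$ arcs of $\A$ leaving $x$ are not covered by $\D'$. Then
\[ \sum_{\D\text{ successful}}\ \prod_{T\in\D}w(T)\ \ge\ \exp\Big(-\frac{2N}{3}-o(v^2)\Big). \]
\end{lem}

\begin{proof}
We pick $I$ triangles one after the other. An arc is \emph{free} if it has not been covered yet, and a triangle is \emph{available} if its three arcs are free. At each step, we pick an available triangle with probability proportional to its weight. After $i\le I$ steps, there are $Nu$ free arcs, where $u=u_i=1-3i/N\ge v^{-b}/2$. In this proof, the implicit constants are absolute for $v$ large.

\emph{Weights.} For every $\alpha\in\A$, free or not, let $Y_\alpha$ be the total weight of the triangles that contain $\alpha$ and whose two other arcs are free. Let $\eta_i=\max_\alpha|Y_\alpha/u^2-1|$ after $i$ steps. We stop the process if $\eta_i>1/10$. The total weight of the available triangles is
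\[ Q_i=\frac13\sum_{\alpha\text{ free}}Y_\alpha=(1\pm\eta_i)\frac{Nu^3}{3}. \]
A triangle counted in $Y_\alpha$, with other arcs $\beta$ and $\gamma$, stops being counted at the next step with probability $(Y_\beta+Y_\gamma\pm v^{-1/2})/Q_i$. Hence, denoting by $\Delta$ the increment over one step and conditioning on the past,
\[ \E[\Delta Y_\alpha]=-\frac{6Y_\alpha}{Nu}\Big(1+O\big(\eta_i+v^{-0.48}\big)\Big). \]
Since $u_i^2/u_{i+1}^2=1+6/(Nu)+O((Nu)^{-2})$, the ratio $\widehat Y_\alpha=Y_\alpha/u^2$ satisfies
\[ \E[\Delta\widehat Y_\alpha]=O\Big(\frac{\eta_i+v^{-0.48}}{Nu}\Big),\qquad \E|\Delta\widehat Y_\alpha|=O\Big(\frac1{Nu}\Big),\qquad |\Delta\widehat Y_\alpha|=O(v^{-0.48}). \]
For the last bound, we used that each of the three newly covered arcs, if different from $\alpha$, lies in at most one triangle with $\alpha$. We have $\sum_{j<i}1/(Nu_j)\le\frac13\log(1/u_i)$. So the martingale part of $\widehat Y_\alpha$ has increments $O(v^{-0.48})$ and total conditional variance $O(v^{-0.48}\log v)$. By Freedman's inequality and a union bound, with probability $1-o(1)$ all these martingales stay within $v^{-1/5}$ of $0$. On this event,
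\[ \eta_i\le2v^{-1/5}+C\sum_{j<i}\frac{\eta_j}{Nu_j} \]
with $C$ absolute, so $\eta_i\le2v^{-1/5}u_i^{-C}$ by the Gronwall lemma. We choose $b$ small enough for this to be at most $v^{-1/10}$. Then the process is not stopped, and $\eta_i\le v^{-1/10}$ for all $i\le I$.

\emph{Degrees.} Let $D_x$ be the number of free arcs leaving $x$. At each step it decreases by $0$ or $1$, and
\[ \E[\Delta D_x]=-\frac{3D_x}{Nu}\big(1+O(\eta_i)\big). \]
As long as $D_x/(vu)\le2$ and $\eta_i\le v^{-1/10}$, the ratio $D_x/(vu)$ therefore has total drift $o(1)$, increments $O(v^{-0.99})$ and total conditional variance $O(v^{-0.99}\log v)$. It starts below $1$. By Freedman's inequality, with probability $1-o(1)$ it stays below $2$ for every $x$. At the end, $D_x\le2v^{1-b}$.

\emph{Links.} Call a triangle \emph{closing} if adding it to $\F_0$ and to the triangles already picked creates a new cycle in some link. At any time, at most $3v$ available triangles containing a given vertex $x$ are closing. Indeed, at most $v$ of them close a path of the link of $x$. For each $y\ne x$, at most two of them close a path of the link of $y$, because $x$ must be the first or the last point of this path, which determines the third vertex. So each step picks a closing triangle containing $x$ with conditional probability $O(v^{1/2+3b}/N)$. By the Chernoff bound, with probability $1-o(1)$ each vertex belongs to at most $v^{2/3}$ picked triangles that were closing. Removing these triangles destroys all the cycles in the links. Hence the outcome is successful.

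\emph{Counting.} With probability at least $1/2$, the outcome is successful and
\[ Q_i\ge Q_i^-:=(1-v^{-1/10})Nu_i^3/3\qquad\text{for all }i<I. \]
A given ordered sequence with this property occurs with probability at most $\prod w(T)/\prod Q_i^-$. So the sum in the statement is at least $\prod_{i<I}Q_i^-/(2\,I!)$. Finally,
\[ \sum_{i<I}3\log u_i=-N+o(v^2)\qquad\text{and}\qquad \frac{(N/3)^I}{I!}=\exp\Big(\frac N3+o(v^2)\Big), \]
which gives the result.
\end{proof}

From now on, we set
\[ a=b/100,\qquad \delta=v^{-a}. \]

\subsection{Decomposable graphs}

We now isolate the two properties of the graph that will be used.

\begin{defn}
Let $1/v\le w_0\le v^{-2/3}$. A graph $G$ with $v$ vertices is \emph{$(\eps,w_0)$-decomposable} if the following hold.
\begin{itemize}
\item[(D1)] Any four vertices, not necessarily distinct, have at least $\eps v$ common neighbours.
\item[(D2)] Let $G'$ be obtained from $G$ by deleting at most $\sqrt\delta\,v$ edges at each vertex, and let $y:E(G')\to[1-\sqrt\delta,1]$. Then there are weights in $[0,w_0]$ on the triangles of $G'$ such that the total weight on each edge $e$ is $y(e)\pm1/v$.
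\end{itemize}
\end{defn}

We say that $G$ is \emph{$\rho$-typical} if, for $1\le j\le4$, any $j$ distinct vertices have $(1\pm v^{-1/4})\rho^jv$ common neighbours.

\begin{lem}\label{lem_decomposable}
Fix $\rho_0>0$ and $d>d_*$. There is $\eps>0$ such that, for $v$ large:
\begin{itemize}
\item[(i)] every $\rho$-typical graph with $\rho\ge\rho_0$ is $(\eps,w_0)$-decomposable, with $w_0=(1+o(1))/(\rho^2v)$;
\item[(ii)] every graph of minimum degree at least $dv$ is $(\eps,w_0)$-decomposable, with $w_0=2(\log v)^2/v$.
\end{itemize}
\end{lem}

\begin{proof}
Property (D1) is clear in case (i), and follows from $d>3/4$ in case (ii).

For (D2) in case (i), we use the edge gadgets of \cite{BKLMO}. Start with the weight $1/(\rho^2v)$ on every triangle of $G'$. The total on an edge $e$ is then $y(e)-r(e)$, with $r(e)=O(\sqrt\delta)$. If $K$ is a copy of $K_5$ containing $e$, define $\psi_{e,K}$ on the triangles of $K$ as $-1/6$ on those sharing exactly one vertex with $e$, and $1/3$ on the others. Its total is $1$ on $e$ and $0$ on all other edges. For each $e$, we add $r(e)$ times the average of $\psi_{e,K}$ over the copies $K\subset G'$ containing $e$. All totals are now exact. Each edge lies in at least $cv^3$ copies of $K_5$ and each triangle in at most $v^2$, so each weight has changed by $O(\sqrt\delta/v)$.

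In case (ii), let $k=\lceil(\log v)^2\rceil$ and let $S$ be a uniform set of $k$ vertices. Keep each edge $e$ of $G'$ inside $S$ independently with probability $y(e)$, and call $H$ the resulting graph on $S$. Condition on a given edge being in $H$. By the Chernoff bounds, $H$ has minimum degree at least $\frac12(d+d_*)k$ except with probability at most $1/v$, and in this case it has a fractional triangle decomposition. Let $w_H$ be such a decomposition if there is one, and $0$ otherwise. Then the weights
\[ \frac{v(v-1)}{k(k-1)}\,\E[w_H] \]
have total $y(e)\pm1/v$ on $e$. Since $w_H\le1$, they are at most $(k-2)/(v-2)$.
\end{proof}

All our lower bounds will come from the next result, whose proof occupies Sections~\ref{sec_absorber} and~\ref{sec_closing}.

\begin{prop}\label{prop_main}
Let $G$ be an $(\eps,w_0)$-decomposable graph with $v$ vertices and $m$ edges. Let $\mathcal C$ be a family of at most three edge-disjoint directed cycles of $G$, of length at most $8$, such that
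\begin{equation}\label{eq_congruence}
m-3v+\sum_{F\in\mathcal C}(|F|-3)\equiv0\pmod 6.
\end{equation}
Then the number of embeddings of $G$ in which the cycles of $\mathcal C$ are faces and all other faces are triangles is at least
\[ (\ee^2w_0)^{-2m/3}\,\ee^{-o(v^2)}, \]
where the error depends only on $\eps$. In particular, there is such an embedding if $v$ is large.
\end{prop}

\section{The absorber}\label{sec_absorber}

We fix $G$ and $\mathcal C$ as in Proposition~\ref{prop_main}. Everything in this section is chosen in $G$ minus the edges of $\mathcal C$, which still satisfies (D1) with $\eps/2$.

\subsection{Ports and reservoir}

We first set aside a family of triangles, to which handles will be attached, and a set $Z$ of edges, from which these handles will be made. Given vertices $x_1,\dots,x_4$, not necessarily distinct, we say that a directed triangle \emph{fits} $(x_1,\dots,x_4)$ if it avoids these vertices and can be written $(p,q,r)$ in such a way that
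\begin{equation}\label{eq_seven}
px_1,\quad px_2,\quad rx_2,\quad rx_3,\quad qx_3,\quad qx_4,\quad px_4
\end{equation}
all belong to $Z$.

\begin{lem}\label{lem_ports}
There is a family of edge-disjoint directed triangles, called \emph{ports}, and a set $Z$ of edges that lie in no port, such that:
\begin{itemize}
\item each vertex lies in at most $2\delta v$ ports and at most $2\delta v$ edges of $Z$;
\item $c\delta v^2\le|Z|\le\delta v^2$;
\item for every $(x_1,\dots,x_4)$, at least $c\delta^8v^2$ ports fit $(x_1,\dots,x_4)$.
\end{itemize}
\end{lem}

\begin{proof}
Fix $x_1,\dots,x_4$. Choosing $p$, then $r$, then $q$ with (D1), we find $cv^3$ directed triangles that avoid the $x_i$ and for which the pairs \eqref{eq_seven} are edges. Call them the candidates for $(x_1,\dots,x_4)$.

Select each directed triangle independently with probability $\delta/v$. By the Chernoff bound and Markov's inequality, the following three events hold together with positive probability: each vertex is in at most $2\delta v$ selected triangles; each quadruple has $c\delta v^2$ selected candidates; and only $O(\delta^2v^2)$ selected triangles share an edge with another one. We discard the latter, and the remaining triangles are the ports. For a given quadruple, at most $O(\delta v)\cdot2\delta v$ candidate ports have one of the edges \eqref{eq_seven} inside a port. So $c\delta v^2$ candidate ports have none.

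Now put each edge that lies in no port into $Z$, independently with probability $\delta$. The number of these candidates for which all the edges \eqref{eq_seven} are in $Z$ has mean at least $c\delta^8v^2$. It depends on at most $4v$ of the random choices, and each of them changes it by at most $v$. By the bounded differences inequality, it is at least half its mean except with probability $\exp(-c\delta^{16}v)$. We conclude by a union bound, and by the Chernoff bound for the size and the degrees of $Z$.
\end{proof}

\subsection{Selectors}

A \emph{gadget} is a graph whose edges are partitioned into \emph{roots}, \emph{private edges}, and directed cycles of length $4$ or $5$, in such a way that all the diagonals of these cycles are roots or private edges. We call it a \emph{selector} if, for every root $e$, we can triangulate each of the cycles by non-crossing diagonals so that the diagonals drawn are $e$ and the private edges, each exactly once. We then say that the selector \emph{takes} $e$.

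\paragraph{Two roots.}
A \emph{chain} from $h_0$ to $h_{10}$ is a sequence of vertex-disjoint edges $h_0,\dots,h_{10}$ in which consecutive edges are joined by all four possible edges. These four edges form a quadrilateral with diagonals $h_{i-1}$ and $h_i$, which we orient arbitrarily. A chain is a selector with roots $h_0$ and $h_{10}$: we draw either $h_{i-1}$ in the $i$-th quadrilateral for all $i$, or $h_i$ for all $i$.

\paragraph{Three roots.}
Take a pentagon with vertices $1,\dots,5$ in cyclic order, and its diagonals
\[ f_1=13,\qquad f_2=14,\qquad f_3=24,\qquad f_4=25,\qquad f_5=35 . \]
Its triangulations are the pairs $\{f_i,f_{i+1}\}$, with indices modulo $5$. Let $e_1,e_2,e_3$ be three new edges. We add four chains, with new intermediate vertices: from $f_2$ to $f_4$, from $f_1$ to $e_1$, from $f_3$ to $e_2$, and from $f_5$ to $e_3$. We declare the $f_i$ to be private. The table below shows that we get a selector with roots $e_1,e_2,e_3$. Each row lists what the pentagon and the four chains take.
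\[
\begin{array}{c|c|c|c|c}
\text{pentagon}&(f_2,f_4)&(f_1,e_1)&(f_3,e_2)&(f_5,e_3)\\ \hline
f_1,f_2&f_4&e_1&f_3&f_5\\
f_2,f_3&f_4&f_1&e_2&f_5\\
f_4,f_5&f_2&f_1&f_3&e_3
\end{array}
\]

\paragraph{More roots.}
Consider a selector with roots $e_1,e_2,h$ and a selector with roots $h,e_3,\dots,e_j$, which share only the edge $h$. Their union, with $h$ private, is a selector with roots $e_1,\dots,e_j$: the part that contains the desired root takes it, and the other part takes $h$. By induction, we obtain a selector $\Sigma$ with $100$ vertex-disjoint roots.

Let $k$ be the number of vertices of $\Sigma$ that are not on a root. We call them \emph{inner} vertices. Given a list of $100$ edges of $G$, not necessarily distinct, a \emph{copy} of $\Sigma$ on this list is a homomorphism from $\Sigma$ to $G$ that sends the roots to the edges of the list, and sends the inner vertices injectively to vertices not covered by the list. Every edge of $\Sigma$ other than a root has an inner endpoint, and each inner vertex is adjacent to at most one root. Therefore, these edges have distinct images.

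\begin{lem}\label{lem_copies}
There are at least $cv^k$ copies of $\Sigma$ on any list.
\end{lem}

\begin{proof}
Only $O(v^{k-1})$ homomorphisms fail the injectivity conditions, so it is enough to count homomorphisms. By (D1), there are $cv^5$ choices for each pentagon with its diagonals, and $cv^2$ for each of the edges $h$ used to combine selectors. It remains to show that any two edges $e,f$ of $G$ are joined by $cv^{18}$ homomorphic images of a chain.

We first count the degenerate chains
\[ e,\quad h_1,\quad xy,\quad h_3,\quad xz,\quad h_5,\quad zx',\quad h_7,\quad x'y',\quad h_9,\quad f, \]
in which consecutive edges are completely joined, but the vertices $x,z,x'$ appear twice. We choose in turn the endpoints of $h_1$, then $x,y$, then the endpoints of $h_9$, then $x',y'$, then $z$, and finally the endpoints of $h_3,h_5,h_7$. Each of these $15$ vertices has to be adjacent to at most four earlier ones, so there are $cv^{15}$ choices by (D1).

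If a pattern with $j$ free vertices has $cv^j$ homomorphisms, and we add to it a twin of a free vertex, then the new pattern has at least $c^2v^{j+1}$ homomorphisms by the Cauchy--Schwarz inequality. We add successively twins of $x$, $z$ and $x'$, and use them for the second occurrence of each of these vertices. This gives $cv^{18}$ images of a chain.
\end{proof}

\subsection{The absorbing property}

We set
\[ s=\lfloor v^{2-b/2}\rfloor. \]
This will be the exact number of edges of $Z$ that are spent on handles.

\begin{prop}\label{prop_absorber}
There is a set of edges $R\supset Z$ and a family $\mathcal Q$ of directed cycles of length $4$ or $5$, with the following properties.
\begin{itemize}
\item[(i)] The set $R$, the ports, the cycles of $\mathcal C$ and the cycles of $\mathcal Q$ are pairwise edge-disjoint. Their union has maximum degree $O(\delta v)$.
\item[(ii)] For every $Z'\subset Z$ of size $s$, the cycles of $\mathcal Q$ can be triangulated so that the diagonals drawn are the edges of $R\setminus Z'$, each exactly once.
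\end{itemize}
\end{prop}

\begin{proof}
We apply Lemma~\ref{lem_template} with $h=|Z|-s$. Note that $s\le h\le\delta v^2$. We keep only $h+s$ elements of $\mathcal Z$, and identify them with the edges of $Z$. We identify $\mathcal Y$ with a set $Y$ of $2h$ edges of $G$, outside $Z$, the ports and $\mathcal C$, with maximum degree $O(\delta v)$. Such a set exists since $G$ has minimum degree at least $\eps v$. For every $\xi\in\mathcal X$, we write its neighbours as a list of $100$ edges, with repetitions if needed. Each vertex of $G$ is covered by $O(\delta v)$ of these lists.

We now place a copy of $\Sigma$ on each list, greedily, as in \cite{BKLO}. Let $K$ be a large constant. A vertex is \emph{saturated} once it has served $K\delta v$ times as an inner vertex, so at most $3kv/K$ vertices are ever saturated. An edge is \emph{forbidden} if it belongs to $Y$, $Z$, a port, a cycle of $\mathcal C$ or an earlier copy. We require each new copy to have no saturated inner vertex, and no forbidden edge except its roots. As long as this rule is followed, the forbidden edges have maximum degree $O(K\delta v)$. So the rule excludes $O(1/K+K\delta)v^k$ copies. For $K$ large enough, Lemma~\ref{lem_copies} shows that a valid copy always remains.

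Let $\mathcal Q$ be the family of the cycles of all the copies, and let $R$ be the union of $Y$, $Z$ and all the private edges. Then (i) holds. Given $Z'$, the set $Z\setminus Z'$ has size $h$, so there is a perfect matching between $\mathcal X$ and $Y\cup(Z\setminus Z')$. We let each selector take the edge to which it is matched. This proves (ii).
\end{proof}

\section{Closing the surface}\label{sec_closing}

Let $G_1$ be the graph $G$ minus the edges of $R$. Let $\F_0$ be the family formed by the ports and the cycles of $\mathcal C$ and $\mathcal Q$. It is open, since these cycles are edge-disjoint.

\subsection{An almost triangular embedding}

Let $\A$ be the set of arcs of $G_1$ that are not used by $\F_0$, and let $G_2$ be the graph $G_1$ minus the edges of $\F_0$. Then $\A$ consists of all the arcs of $G_2$, together with the arcs of the reversed cycles of $\F_0$, which we call \emph{exceptional}. There are $O(\delta v^2)$ exceptional arcs, and $|\A|=2m-O(\delta v^2)$.

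\begin{lem}\label{lem_weights}
There are nonnegative weights $w$ on the directed triangles of $\A$, with total $1\pm1/v$ on each arc, such that $w(T)=O(w_0)$ for all $T$, and $w(T)\le(1+o(1))w_0$ if $T$ has no exceptional arc.
\end{lem}

\begin{proof}
We fill each reversed cycle of $\F_0$ with a random triangulated disc. As long as the current cycle has length more than $4$, we take four consecutive vertices $x_1,\dots,x_4$ and a uniform common neighbour $z$ of them in $G_2$, not yet in the disc. We add the triangles $(x_i,x_{i+1},z)$ for $i=1,2,3$, and we replace $x_2,x_3$ by $z$ in the cycle. When the length is $3$ or $4$, we join the whole cycle to one more such vertex. The disc covers each arc of the reversed cycle once, and each of its other edges once in each direction. By (D1), each new vertex takes any given value with conditional probability $O(1/v)$.

Let $w_1(T)$ be the expected number of discs that contain $T$. It has total $1$ on each exceptional arc, and the same total $\lambda(e)$ on both arcs of an edge $e$ of $G_2$. Recall that $\F_0$ has $O(\delta v^2)$ cycles, of which $O(\delta v)$ go through any given vertex. Every inner edge of a disc has a new endpoint, so
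\[ \lambda(e)=O(\delta v)\cdot O(1/v)+O(\delta v^2)\cdot O(1/v^2)=O(\delta). \]
Every triangle of a disc has either an exceptional arc and one new vertex, or at least two new vertices. Hence $w_1(T)=O(1/v)$ for all $T$, and $w_1(T)=O(\delta/v)$ if $T$ has no exceptional arc.

We now apply (D2) to $G'=G_2$ and $y=1-\lambda$, and give the resulting weight of each triangle to both of its orientations. Adding $w_1$ proves the lemma, since $w_0\ge1/v$.
\end{proof}

We apply Lemma~\ref{lem_greedy} to $\A$, $\F_0$ and $w$. Here $I=2m/3-O(v^{2-a})$, and a family of arc-disjoint triangles has $O(\delta v^2)$ members with an exceptional arc. So the product of the weights of any successful family is at most $w_0^{2m/3}\ee^{o(v^2)}$, and
\begin{equation}\label{eq_successful}
\text{the number of successful families is at least }(\ee^2w_0)^{-2m/3}\,\ee^{-o(v^2)}.
\end{equation}

We fix a successful family $\D$, with its subfamily $\D'$. The graph $G_1$ is connected by (D1). By Lemma~\ref{lem_open}, it has an embedding in which all the cycles of $\F_0\cup\D'$ are faces. We call the other faces \emph{holes}. They are closed walks of length at least $3$, which may repeat vertices. In total, the holes have at most $3v^{1-b}$ corners at each vertex.

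\subsection{Adding handles}

\begin{lem}\label{lem_handles}
We can insert exactly $s$ edges of $Z$ in this embedding so that the cycles of $\mathcal C$, $\mathcal Q$ and $\D'$ are still faces, and all other faces are triangles.
\end{lem}

\begin{proof}
We use two moves, each of which adds a handle.

\emph{Shortening a hole.} A \emph{window} is a sequence of four consecutive corners of a hole of length at least $4$, at vertices $x_1,\dots,x_4$ with $x_1\ne x_4$. Consecutive vertices are distinct, and $x_2\ne x_4$ because $x_3$ has degree at least $2$. Let $(p,q,r)$ be an unused port that fits $(x_1,\dots,x_4)$. The seven edges \eqref{eq_seven} are distinct. Assume that none of them has been inserted yet, and insert them in the order in which they are listed. The first one merges the port with the hole, into the face
\[ (\dots,x_1,p,q,r,p,x_1,x_2,x_3,x_4,\dots). \]
The next six cut off successively the triangles
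\begin{equation}\label{eq_triangles}
(p,x_1,x_2),\quad(r,p,x_2),\quad(r,x_2,x_3),\quad(q,r,x_3),\quad(q,x_3,x_4),\quad(p,q,x_4).
\end{equation}
What remains is the hole $(\dots,x_1,p,x_4,\dots)$. Its corners at $x_2$ and $x_3$ have been replaced by one \emph{new corner} at $p$, so its length has decreased by $1$.

\emph{Joining two ports.} Let $(x_1,x_2,x_3)$ be an unused port and set $x_4=x_1$. If $(p,q,r)$ is an unused port that fits $(x_1,\dots,x_4)$, then \eqref{eq_seven} consists of six distinct edges. Inserting them replaces the two ports by the six triangles \eqref{eq_triangles}.

\emph{Order of the moves.} We shorten the holes one at a time, until they are all triangles. A hole of length at least $4$ has a window, since otherwise it would be $3$-periodic and would repeat an arc. We start with any window. After that, we take alternately the four corners that begin with the most recent new corner, and the four corners that end with it. We always choose $p$ different from the vertices of the current window and of the two corners on each side of it. This ensures that the next four corners do form a window. With this rule, a corner that belongs to a window disappears during that move or one of the next two, unless the hole has become a triangle. Moreover, the current hole has at most two new corners at any time.

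Let $s'$ be the number of edges inserted once all the holes are triangles. Then $s'\le21v^{2-b}\le s$. We claim that $s'\equiv s\pmod6$. By Proposition~\ref{prop_absorber}(ii), triangulating the faces of $\mathcal Q$ takes $|R|-s$ diagonals. If we do this in an arbitrary way, we get a map, possibly with multiple edges, with $v$ vertices and $m-s+s'$ edges. Its faces outside $\mathcal C$ are triangles. Comparing \eqref{eq_euler} with \eqref{eq_congruence} proves the claim. We therefore finish by joining $(s-s')/6$ pairs of ports.

\emph{A suitable port always exists.} The \emph{load} of a vertex is the number of inserted edges incident to it. A vertex is \emph{heavy} if its load is at least $v^{1-b/4}$, and we only ever use ports with no heavy vertex. Once a vertex is heavy, it only receives edges through its original corners in the holes and through at most two new corners, and each corner receives $O(1)$ edges. So all loads stay below
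\[ v^{1-b/4}+O(v^{1-b})\le2v^{1-b/4}. \]
Since at most $s$ edges are inserted, there are at most $2v^{1-b/4}$ heavy vertices.

Now fix $(x_1,\dots,x_4)$, and recall that each vertex lies in at most $v$ ports. A port that fits can be ruled out for four reasons: it is already used; it has a heavy vertex; it contains one of the at most eight vertices to be avoided; or one of the edges \eqref{eq_seven} is already inserted. Altogether, this rules out $O(v^{2-b/4})$ ports. By Lemma~\ref{lem_ports}, at least $c\delta^8v^2=cv^{2-0.08b}$ ports fit, so one of them can be used. The same count provides the first port in a move of the second kind.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_main}]
Let $Z'$ be the set of the $s$ edges inserted in Lemma~\ref{lem_handles}. The edges of $G$ that are still missing are those of $R\setminus Z'$. By Proposition~\ref{prop_absorber}(ii), we can insert them as the diagonals of a triangulation of the faces of $\mathcal Q$. This gives an embedding of $G$ in which the cycles of $\mathcal C$ are faces and all other faces are triangles.

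All the triangles of $\D'$ are faces of this embedding. Hence $\D$ differs from its set of triangular faces by $O(v^{2-a})$ triangles. It follows that each embedding arises from at most $v^{O(v^{2-a})}=\ee^{o(v^2)}$ successful families, and we conclude by \eqref{eq_successful}.
\end{proof}

\subsection{The genus of dense graphs}

\begin{proof}[Proof of Theorem~\ref{thm_genus}]
The two expressions are lower bounds by the Euler formula. Let $G$ be either a graph of minimum degree at least $dv$, or $G(v,p)$. By Lemma~\ref{lem_decomposable}, the graph $G$ and all the graphs obtained from it by deleting at most ten edges are decomposable. For $G(v,p)$, this holds with probability $1-o(1)$, since all these graphs are then $p$-typical by the Chernoff bound.

Let $j\in\{0,\dots,5\}$ be such that $j\equiv3v-m\pmod6$. We apply Proposition~\ref{prop_main} with $\mathcal C$ consisting of one cycle of length $3+j$, which exists by (D1). By \eqref{eq_euler}, the embeddings that we obtain have genus $(m-3v+6+j)/6$, as desired. If $j=0$ and $G$ has minimum degree at least $dv$, they are triangular and there are at least $v^{(2/3-o(1))m}$ of them. Conversely, there are at most $v^{2m/3}$ triangular embeddings, since we can list the faces by repeatedly giving the third vertex of the face that contains the first uncovered arc.

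For the non-orientable genus, recall that the triangles $\{i,i+1,i+2\}$, for $i\in\mathbb Z/5\mathbb Z$, form a M\"obius band with graph $K_5$. Its boundary is the $5$-cycle made of the edges $\{i,i+2\}$. Choose $t\in\{1,2\}$ and $j\in\{0,1,2\}$ such that $j\equiv3v-m+3t\pmod6$. Take $t$ copies of $K_5$ and a cycle of length $3+j$ in $G$, all vertex-disjoint, and delete the edges $\{i,i+1\}$ of each copy. In the remaining graph, the $t$ boundary cycles and the cycle of length $3+j$ satisfy \eqref{eq_congruence}. We apply Proposition~\ref{prop_main}, and then replace the $t$ pentagonal faces by M\"obius bands. This embeds $G$ in a non-orientable surface of genus $(m-3v+6+j)/3$.

Finally, let $d<d_*$. There are arbitrarily large graphs of minimum degree at least $dv$ with no fractional triangle decomposition. In such a graph, replace each vertex by six non-adjacent twins. The new graph has the same relative minimum degree, and its numbers of vertices and edges are multiples of $6$. It has no fractional triangle decomposition, since this would project to the original graph. If one of the two formulas held for it, it would triangulate a surface, and giving weight $1/2$ to each face would yield such a decomposition.
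\end{proof}

\section{Combinatorial asymptotics}\label{sec_asympt}

\subsection{The upper bound}

We say that a graph of density $\rho$ is \emph{$\kappa$-irregular} if there are sets of vertices $A,B$ such that the number of arcs from $A$ to $B$ differs from $\rho|A||B|$ by at least $\kappa v^2$.

\begin{prop}\label{prop_upper}
Assume that $n\to+\infty$ and that $\rho\le1$ stays bounded away from $0$. Then
\[ \log L(n,g)\le n\log\frac{6n}{\ee}-3n\varphi(\rho)+o(n). \]
For each $\kappa>0$, the triangulations whose graph is $\kappa$-irregular satisfy the same bound with an additional term $-cn$, where $c=c(\kappa)>0$.
\end{prop}

Graphs that are far from quasirandom can have many more triangular embeddings than typical ones, so we must show that they are rare enough to compensate. The two effects will cancel exactly, thanks to Shearer's inequality.

\begin{proof}
We bound the number of pairs $(G,\D)$, where $G$ is a graph on $\{1,\dots,v\}$ with $3n$ edges and $\D$ is a partition of its arcs into $2n$ directed triangles. Note that $6n=(1+o(1))\rho v^2$. Fix $\eta>0$. We write $\err$ for any quantity that tends to $0$ when first $n\to+\infty$ and then $\eta\to0$.

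By Szemer\'edi's regularity lemma \cite{Sz}, the vertices of $G$ can be split into classes $V_1,\dots,V_k$, whose sizes differ by at most $1$, such that $1/\eta\le k\le K(\eta)$ and all but $\eta k^2$ pairs of classes are $\eta$-regular. Let $W_{ij}$ be the number of arcs from $V_i$ to $V_j$, divided by $|V_i||V_j|$. The \emph{type} of a triple of vertices is the triple of their classes. Let $\mu$ be the law of the type of a uniform triangle of $\D$, written from a uniform starting vertex. There are only $\ee^{O(v)}$ possibilities for the partition, $W$ and $\mu$, so we may fix them.

The first two vertices of the random triangle form a uniform arc of $G$. Hence the three two-dimensional marginals of $\mu$ are all equal to
\[ \nu_{ij}=(1+o(1))\frac{W_{ij}}{\rho k^2}. \]
We set $\Lambda=\sum_{i,j}\nu_{ij}\log W_{ij}$, and denote the entropy by $H$. Shearer's inequality gives
\begin{equation}\label{eq_shearer}
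H(\mu)\le\frac32H(\nu)=3\log k+\frac32\log\rho-\frac32\Lambda+o(1).
\end{equation}

\emph{Counting the graphs.} Let $\chi(x)=-(1-x)\log(1-x)$. Choosing the edges between each pair of classes, we see that the logarithm of the number of graphs $G$ is at most
\begin{equation}\label{eq_graphs}
\frac{v^2}{2k^2}\sum_{i,j}\big(-W_{ij}\log W_{ij}+\chi(W_{ij})\big)+o(n)\le-3n\Lambda+\frac{3n}{\rho}\chi(\rho)+o(n).
\end{equation}
Here we used that $\chi$ is concave and that the $W_{ij}$ have mean $\rho+o(1)$. If $G$ is $\kappa$-irregular and $\eta$ is small, then the $W_{ij}$ have variance at least $c(\kappa)$. Since $\chi''\le-1$, we then gain a term $-cn$ in \eqref{eq_graphs}.

\emph{Counting the partitions.} Fix $G$, and let $M$ be the number of partitions $\D$ with the given $\mu$. Pick one uniformly, and list its triangles as $T_1,\dots,T_{2n}$, in a uniform order and with uniform starting vertices. The entropy of this list is
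\[ \log M+\log\big((2n)!\,3^{2n}\big)=\log M+2n\big(\log(\rho v^2)-1\big)+o(n). \]

For a type $t=(i,j,l)$, let $\Delta_t$ be the number of triples of type $t$ that form a triangle of $G$. Let $\zeta=(3\eta)^{1/3}$ and
\[ B_t=(v/k)^3(W_{ij}+\zeta)(W_{jl}+\zeta)(W_{li}+\zeta). \]
If the three classes are distinct and pairwise $\eta$-regular, the triangle counting lemma gives $\Delta_t\le(1+o(1))(v/k)^3(W_{ij}W_{jl}W_{li}+3\eta)\le(1+o(1))B_t$. The other types have total $\mu$-mass $O(\eta/\rho)$, and they satisfy $\Delta_t\le(1+o(1))\zeta^{-3}B_t$. Moreover, $\sum\nu_{ij}\log(W_{ij}+\zeta)\le\Lambda+O(\zeta/\rho)$. Therefore, with $\Delta_t^+=\max(\Delta_t,B_t)$,
\begin{equation}\label{eq_types}
\sum_t\mu(t)\log\Delta_t^+\le3\log(v/k)+3\Lambda+\err .
\end{equation}

We now reveal the list one triangle at a time. At time $h$, we first reveal the type of $T_h$, which has law $\mu$. Then $T_h$ is one of the triples of this type that form a triangle of $G$ and have no arc in $T_1,\dots,T_{h-1}$. Condition on $\D$ and $T_h$. There are $O(v^2)$ triples that belong to $\D$ or share an arc with $T_h$. Any other triangle of $G$ has its arcs in three distinct triangles of $\D\setminus\{T_h\}$. These all come after $T_h$ with probability at most $u_h^3$, where $u_h=(2n-h)/(2n-1)$. By Jensen's inequality,
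\[ H(T_h\mid T_1,\dots,T_{h-1})\le H(\mu)+\sum_t\mu(t)\log\big(u_h^3\Delta_t^++O(v^2)\big). \]
We have $\Delta_t^+\ge c(\eta)v^3$, and the average of $\log(u_h^3+O(1/v))$ over $h$ tends to $-3$. Summing over $h$ and using \eqref{eq_shearer} and \eqref{eq_types}, we obtain
\[ \log M\le2n\Big(\log v+\frac12\log\rho+\frac32\Lambda-2+\err\Big). \]

When we add this to \eqref{eq_graphs}, the terms in $\Lambda$ cancel. What remains is
\[ n\log(\rho v^2)-4n+\frac{3n}{\rho}\chi(\rho)+n\cdot\err=n\log\frac{6n}{\ee}-3n\varphi(\rho)+n\cdot\err, \]
and we let $\eta\to0$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems~\ref{thm_count} and~\ref{thm_complete}]
It is enough to prove Theorem~\ref{thm_count} along sequences for which $\rho$ converges.

\emph{Positive limit.} Since $n-v$ is even, we have $3n\equiv3v\pmod6$. A uniform graph on $\{1,\dots,v\}$ with $3n$ edges is $\rho$-typical with probability $1-o(1)$. Indeed, $G(v,\rho)$ fails to be typical with probability at most $\exp(-c\sqrt v)$, and it has exactly $3n$ edges with probability at least $v^{-2}$. By Lemma~\ref{lem_decomposable}(i) and Proposition~\ref{prop_main} with $\mathcal C=\emptyset$,
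\[ L(n,g)\ge\binom{\binom v2}{3n}\Big(\frac{\rho^2v}{\ee^2}\Big)^{2n}\ee^{-o(n)}=\exp\Big(n\log\frac{6n}{\ee}-3n\varphi(\rho)-o(n)\Big), \]
where the last step is the Stirling formula. This matches Proposition~\ref{prop_upper}. For $\rho=1$, we have $6n=v(v-1)$, and we get Theorem~\ref{thm_complete}. In general, $v\log n=o(n)$, so $v!=\ee^{o(n)}$ and $n^{2g}=n^n\ee^{o(n)}$. Theorem~\ref{thm_count} then follows from \eqref{eq_labels}.

\emph{Zero limit.} Now $\varphi(\rho)\to0$, and the upper bound follows from $\ts\le\tau$ and \eqref{eq_BL}. For the lower bound, note that adding a vertex of degree $3$ inside the root face is an injection, which keeps the triangulation simplicial. So $\ts(n,g)$ is nondecreasing in $n$.

Fix $\rho_0\in(0,1)$. For fixed $g$, the density $6(v+2g-2)/(v(v-1))$ is decreasing in $v$. Let $n_0\ge2g$ be the smallest integer with $\rho(n_0,g)\le\rho_0$. Then $\rho(n_0,g)\to\rho_0$. Moreover, $2g\le n_0\le n$ for $n$ large, so $n_0/n\to1$. By the first case,
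\[ \ts(n,g)\ge\ts(n_0,g)=n^{2g}\exp\Big(n\log\frac6\ee-3n\varphi(\rho_0)+o(n)\Big). \]
We conclude by letting $\rho_0\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_typical}]
The second statement follows from the last part of Proposition~\ref{prop_upper} and the lower bound on $L(n,g)$ that we have just proved.

For the first one, fix $K\ge1$ and $\eta>0$. We bound the number of rooted cubic maps with $2n$ vertices that contain $k=\lceil\eta n\rceil$ vertex-disjoint cycles of length at most $K$. Choose a spanning tree that contains all but one edge of each of these cycles, and cut the $n+1$ edges that are not in the tree. There are $C^n$ possibilities for the resulting plane tree with its half-edges. There are $C^n$ ways to restore the $k$ short cycles, with $C$ depending on $K$, since each of them is closed by two half-edges at distance at most $K$ in the tree. Finally, there are at most $(2n+2)^{n+1-k}$ ways to match the other half-edges. In total, this gives at most $C^nn^{n+1-k}$ maps.

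On the other hand, Theorem~\ref{thm_count} gives $\ts(n,g)\ge C^{-n}n^{n+2-v}$, with $v=o(n)$. So with probability $1-o(1)$, the dual map has fewer than $k$ disjoint cycles of length at most $K$. Its degrees are bounded, so only $O(\eta n)$ of its vertices are then within distance $K$ of such a cycle, with an implicit constant that depends only on $K$. The root is uniform given the unrooted map,  and $\eta$ and $K$ are arbitrary. This proves the local convergence.
\end{proof}

\end{document}
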